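\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newcommand{\Haus}{\dim_{\mathrm{H}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\hgt}{\operatorname{ht}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Sums of numbers with restricted digits]{Sums of numbers with restricted digits:\\ positive density and absolute continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

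\begin{abstract}
We study sums of restricted digit sets in pairwise multiplicatively independent bases whose dimensions add up to more than one. We prove that the convolution of the natural Cantor measures has a density in $L^2$. For integer bases, this settles a problem left open by Nazarov, Peres and Shmerkin. We also prove that the corresponding sumset of integers has positive upper density. In particular, this holds for the sums of distinct powers of $3$ and distinct powers of $4$, which answers the remaining half of a question of Burr, Erd\H{o}s, Graham and Li. For every $N\geq2$ the sumset has at least $N/C^{\log^*N}$ elements up to $N$, and the iterated logarithm cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns sums of sets defined by digit restrictions in different bases, in the range where the sums ought to be large. Most of the work is about Cantor measures and their Fourier transforms, but the problem is easiest to state for integers.

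\begin{defn}
Let $b\geq2$, and let $D\subset\{0,\dots,b-1\}$ contain $0$ and at least one other digit. We write $B_{b,D}$ for the set of non-negative integers all of whose base $b$ digits lie in $D$, and we put $B_b=B_{b,\{0,1\}}$.
\end{defn}

The following question goes back to Burr, Erd\H{o}s, Graham and Li, see \cite{BEGL}, \cite{HM} and \cite{Bl}.

\begin{ques}\label{Q}
Does $B_3+B_4$ have positive density, or at least positive upper density?
\end{ques}

Here is the reason to expect a large sumset. Take $q$ pairs $(b_i,D_i)$ and put
\[
s=\sum_{i=1}^q\frac{\log\#D_i}{\log b_i}.
\]
There are about $N^s$ tuples $(x_1,\dots,x_q)$ with $x_i\in B_{b_i,D_i}\cap[0,N]$, and a linear form with integer coefficients takes $O(N)$ values on them. If $s<1$, most values are missed. If $s>1$, a typical value should be taken about $N^{s-1}$ times. For $B_3+B_4$ we have $s=1.13\ldots$.

Yu \cite{Yu} studied the equation $x+y=z$ on $B_a\times B_b\times B_c$ for pairwise multiplicatively independent bases. He proved that it has $O(N^\epsilon)$ solutions up to $N$ when $s<1$, and he conjectured that it has $N^{s-1+o(1)}$ solutions when $s>1$. Towards Question \ref{Q}, Hasler and Melfi \cite{HM} showed that $B_3+B_4$ has $\gg N^{0.97777}$ elements up to $N$, and the results of Glasscock, Moreira and Richter \cite{GMR} give $N^{1-o(1)}$. Arguments based on dimension lose a factor $N^{o(1)}$, so they do not detect density. Some loss is also real: in 2026 a prover of Google DeepMind showed that $B_3+B_4$ has lower density zero, see \cite{Bl}.

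\begin{defn}
A system $(b_i,D_i)_{i\leq q}$ with $q\geq2$ is \emph{supercritical} if $s>1$ and $\log b_i/\log b_j$ is irrational whenever $i\neq j$.
\end{defn}

We show that the loss is bounded at most scales, and we determine how large it can be at the others. All logarithms are in base $2$, and $\log^*N$ is the number of times that $\log$ must be applied to $N$ to reach a value at most $1$.

\begin{thm}\label{MAIN}
Let $(b_i,D_i)_{i\leq q}$ be supercritical, and let $\Sigma=B_{b_1,D_1}+\dots+B_{b_q,D_q}$.
\begin{enumerate}
\item The set $\Sigma$ has positive lower logarithmic density. In particular, it has positive upper density.
\item There is a constant $C$ such that $\#(\Sigma\cap[0,N])\geq N/C^{\log^*N}$ for all $N\geq2$.
\item Let $c_1,\dots,c_q$ be non-zero integers. There are a constant $C$ and numbers $R_n\geq1$, with $R_n\leq C\log^*(2^n)$ and $R_1+\dots+R_n\leq Cn$, such that the following holds for $N=2^n$, $n\geq1$. For at least $N/C^{R_n}$ integers $m$, the number of solutions of
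\[
c_1x_1+\dots+c_qx_q=m,\qquad x_i\in B_{b_i,D_i}\cap[0,N],
\]
lies between $N^{s-1}/C$ and $C^{R_n}N^{s-1}$.
\end{enumerate}
\end{thm}

Part (1) answers what remained of Question \ref{Q}. Part (2) is optimal for $B_3+B_4$ apart from the value of $C$, see Section \ref{sharp}. Part (3) gives the count predicted by Yu for the shifted equation $x+y=z+m$, for a positive proportion of the shifts at most scales. It does not decide his conjecture, which concerns the single shift $m=0$.

\section{Proof of Theorem \ref{MAIN}: convolutions of Cantor measures}

Let $\mu_{b,D}$ be the law of $\sum_{n\geq1}\omega_nb^{-n}$, where the $\omega_n$ are independent and uniform on $D$. Let $K_{b,D}$ be its support. Given a system, we put $K=K_{b_1,D_1}\times\dots\times K_{b_q,D_q}$. For $\bt\in\R^q$, we write $\mu_\bt$ for the law of $t_1X_1+\dots+t_qX_q$, where the $X_i$ are independent with laws $\mu_{b_i,D_i}$. Our main result for these measures is the following.

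\begin{thm}\label{AC}
Let the system be supercritical, let $t_1,\dots,t_q$ be non-zero real numbers, and suppose that $t_2/t_1$ is algebraic.
\begin{enumerate}
\item The measure $\mu_\bt$ has a density in $L^2(\R)$. In particular, the set $t_1K_{b_1,D_1}+\dots+t_qK_{b_q,D_q}$ has positive Lebesgue measure.
\item For $\mu_\bt$-almost every $x$ we have $\Haus\{y\in K:\bt\cdot y=x\}=s-1$.
\item If $s>2$, then the density is continuous, and so the sumset contains an interval.
\end{enumerate}
\end{thm}

For two bases, Furstenberg's sumset conjecture predicts that the sumset has dimension one. This was proved by Peres and Shmerkin \cite{PS}, and for general invariant sets by Hochman and Shmerkin \cite{HS}. Nazarov, Peres and Shmerkin \cite{NPS} showed, for two central Cantor measures, that $\mu_{(1,t)}$ has dimension one for every $t\neq0$. They also showed that for integer bases it is singular for a dense $G_\delta$ set of $t$. Thus Theorem \ref{AC} needs some arithmetic hypothesis. They left open whether the plain convolution, with $t=1$, is absolutely continuous.

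Shmerkin and Solomyak \cite{SS} proved absolute continuity for $t$ outside a set of dimension zero, but their exceptional set is not explicit. Algom, Rodriguez Hertz and Wang \cite{ARW} recently treated certain prescribed pairs of dynamically defined measures. As far as we know, the convolution of the middle-third and middle-half Cantor measures was not covered by any earlier result. Part (2) shows that the upper bound in Furstenberg's slicing problem, proved in \cite{Sh}, \cite{Wu} and \cite{CS}, is attained on a set of positive measure in each of these directions.

Theorems \ref{MAIN} and \ref{AC} follow from one Fourier estimate. The measure $\mu_{b,D}$ is a dilate of $\mu_{b,D/\gcd D}$, and $|\widehat{\mu_\bt}|$ depends only on the numbers $|t_i|$. So it is enough to consider the case
\begin{equation}\label{norm}
\gcd D_i=1,\qquad t_1=1,\qquad \Lambda^{-1}\leq t_i\leq\Lambda,
\end{equation}
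for some $\Lambda\geq1$. From now on we write $a=b_1$, $b=b_2$ and $t=t_2$. For $k\geq0$, let $\alpha_k$ and $\beta_k$ be the largest powers of $a$ and $b$ not exceeding $2^k$. Put
\[
\phi_k(\xi)=(\xi/\alpha_k,\ t\xi/\beta_k)\in\R^2/\Z^2,\qquad \rho=\frac1{4ab},\qquad I_r=[2^r,2^{r+1}).
\]
We use $\|\cdot\|$ for the distance to $\Z^2$ in the maximum norm.

\begin{defn}
The set of \emph{active positions} of an integer $\xi$ is
\[
S(\xi)=\{0\}\cup\{k\geq1:\|\phi_k(\xi)\|>\rho\}.
\]
The \emph{top} of $\xi\neq0$ is $\tau(\xi)=\lfloor\log|\xi|\rfloor$. An integer $r\geq2$ is \emph{exceptional} for $t$ if some integer $\eta$ with top $j\in I_r$ has at most $(\log r)^2$ active positions in $[j-2^{r-2},j]$. We write $R(t,X)$ for the number of exceptional $r$ with $2^r\leq2\log X$.
\end{defn}

\begin{thm}\label{FOUR}
For every supercritical system and every $\Lambda$ there is a constant $C$ such that, under \eqref{norm}, for all $X\geq2$,
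\[
\sum_{\xi\in\Z,\ |\xi|\leq X}|\widehat{\mu_\bt}(\xi)|^2\leq C^{1+R(t,X)}.
\]
\end{thm}

\begin{prop}\label{EXC}
Let $t>0$. There is a constant $C=C(a,b,t)$ with the following properties.
\begin{enumerate}
\item $R(t\beta_n/\alpha_n,2^n)\leq C\log^*(2^n)$ for all $n\geq1$.
\item $\sum_{1\leq n\leq M}R(t\beta_n/\alpha_n,2^n)\leq CM$ for all $M\geq1$.
\item If $t$ is algebraic, then $R(t\alpha_n/\beta_n,X)\leq C+\log(n+1)$ for all $n\geq0$ and $X\geq2$.
\end{enumerate}
\end{prop}

The usual route to absolute continuity, as in \cite{SS}, is to split the measure into a factor of dimension one and a factor with power Fourier decay. The first factor costs $|\xi|^\epsilon$ and the second pays for it. Here the Fourier transform is exponentially small in $w=\#S(\xi)$. However, the theorems of Senge and Straus \cite{SeSt} and Stewart \cite{St} give only $w\gg\log\log|\xi|/\log\log\log|\xi|$ for $t=1$, which is far too little. We do not improve this bound. Instead, we reduce the cost from $|\xi|^\epsilon$ to $2^{\epsilon w}$.

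\begin{proof}[Proof of Theorem \ref{MAIN} based on Theorem \ref{FOUR} and Proposition \ref{EXC}]
Let $f_n(m)$ be the number of solutions in part (3). We first bound $\sum_mf_n(m)^2$. For this purpose we may absorb $\gcd D_i$ into $c_i$.

Let $P_i$ be the largest power of $b_i$ not exceeding $2^n$, and put $t_i=c_iP_i/(c_1P_1)$. Then $|t_2|=|c_2/c_1|\beta_n/\alpha_n$. The first digits of $X_i$ form a uniform element $x_i$ of $B_{b_i,D_i}\cap[0,P_i)$ with $|P_iX_i-x_i|\leq1$. So if two independent tuples give the same value of $\sum c_ix_i$, then the corresponding samples $Y,Y'$ of $\mu_\bt$ satisfy $|Y-Y'|\leq C2^{-n}$. Using a Fej\'er kernel of degree a small multiple of $2^n$, we see that this has probability at most
\[
C2^{-n}\sum_{|\xi|\leq2^n}|\widehat{\mu_\bt}(\xi)|^2\leq 2^{-n}C^{1+R(|t_2|,2^n)}.
\]
Fix $n_0$ with $2^{n_0}\geq\max b_i$, so that $P_i>2^{n-n_0}$. After shifting the index by $n_0$, we obtain
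\[
\sum_mf_n(m)^2\leq C^{R_n}N^{2s-1},\qquad N=2^n,
\]
where the $R_n$ have the stated properties by Proposition \ref{EXC}(1),(2).

We have $\sum_mf_n(m)\asymp N^s$, and $f_n$ is supported on $O(N)$ integers. If $C'$ is large, the $m$ with $f_n(m)<N^{s-1}/C'$ carry at most a quarter of this sum, and so do the $m$ with $f_n(m)>C'C^{R_n}N^{s-1}$. Part (3) follows.

Taking all $c_i=1$ gives $\#(\Sigma\cap[0,q2^n])\geq2^n/C^{R_n}$, which proves part (2). Finally, $R_n$ is bounded by a constant for at least half of the $n\leq M$. Hence, for large $M$,
\[
\sum_{m\in\Sigma\cap[1,q2^M]}\frac1m\geq\frac1{2q}\sum_{n=1}^M2^{-n}\#(\Sigma\cap[1,q2^n])\gg M.
\]
This proves part (1).
\end{proof}

A \emph{cylinder of generation $n$} is a subset of $K$ obtained by fixing, in each coordinate $i$, the digits of index $k$ with $b_i^k\leq2^n$. It is an image of $K$ under a diagonal affine map with ratios $\asymp2^{-n}$. The measure $\nu=\prod_i\mu_{b_i,D_i}$ gives it mass $\asymp2^{-ns}$.

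\begin{proof}[Proof of Theorem \ref{AC} based on Theorem \ref{FOUR} and Proposition \ref{EXC}]
We normalize as in \eqref{norm}. By Proposition \ref{EXC}(3) with $n=0$, the series $\sum_{\xi\in\Z}|\widehat{\mu_\bt}(\xi)|^2$ converges. So the reduction of $\mu_\bt$ modulo $1$ has a density in $L^2$. The periodic extension of this density dominates the compactly supported measure $\mu_\bt$, and part (1) follows.

For part (2), the upper bound is contained in Theorem \ref{SLICE} below. Let $f$ be the density of $\mu_\bt$. For a cylinder $Q$ of generation $n$, let $f_Q$ be the density of the image of $\nu|_Q$ under $y\mapsto\bt\cdot y$. This image is a rescaled copy of a measure $\mu_{\bt'}$ with $t_1'=1$ and $t_2'=t\alpha_n/\beta_n$. Theorem \ref{FOUR} and Proposition \ref{EXC}(3) therefore give
\[
\sum_Q\|f_Q\|_2^2\leq(n+2)^C2^{-n(s-1)}.
\]
The conditional measures $\nu_x$ of $\nu$ on the fibres satisfy $\nu_x(Q)=f_Q(x)/f(x)$. By the Borel--Cantelli lemma, for $\mu_\bt$-almost every $x$ we have $\sum_Q\nu_x(Q)^2\leq2^{-n(s-1-o(1))}$. So $\nu_x$ has finite energy for every exponent below $s-1$, which gives the lower bound.

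For part (3), separate the digits of even and odd index. This writes $\mu_\bt$ as the convolution of two measures attached to the system $(b_i^2,D_i)_{i\leq q}$, which has total dimension $s/2>1$. Both have densities in $L^2$ by part (1), so their convolution has a continuous density.
\end{proof}

\section{Preliminaries}

The letters $c$ and $C$ denote positive constants which depend only on the system and on $\Lambda$, and which may change from line to line. Further dependence is shown by subscripts. An interval of positions is a set of consecutive integers, and its length is its cardinality. For $\cG\subset\Z$, we write $p\cG$ for the $p$-fold sumset, and we put
\[
T(\cG)=\{\tau(\xi-\xi'):\xi,\xi'\in\cG,\ \xi\neq\xi'\}.
\]

\subsection{Active positions}
Let $x_k(\xi)$ be the multiple of $\alpha_k$ nearest to $\xi$, and let $y_k(\xi)$ be the multiple of $\beta_k$ nearest to $t\xi$, with ties broken downwards. Put $g(p)=\lceil\log(4abp/\rho)\rceil$.

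\begin{lem}\label{BASIC}
\begin{enumerate}
\item If $k\geq1$ and $k\notin S(\xi)$, then $x_k(\xi)=x_{k-1}(\xi)$ and $y_k(\xi)=y_{k-1}(\xi)$.
\item Let $\eta$ be a signed sum of at most $2p$ integers $\xi_n$, and let $g=g(p)$. Then every $k\in S(\eta)$ satisfies
\begin{equation}\label{sum}
\sum_n\ \sum_{i\in S(\xi_n)\cap[k-g,k]}2^{i-k}\geq\frac{\rho}{2ab}.
\end{equation}
In particular, $S(\eta)\subset\bigcup_nS(\xi_n)+[0,g]$.
\item Every $\eta\neq0$ has an active position in $[\tau(\eta),\tau(\eta)+C]$.
\item Every finite $\cG\subset\Z$ satisfies $\#\cG\leq2^{\#T(\cG)}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $|\xi-x_k|\leq\rho\alpha_k<\alpha_{k-1}/2$, and $x_k$ is a multiple of $\alpha_{k-1}$. The same argument applies to $y_k$.

If $i$ is the largest element of $S(\xi)\cap[0,k]$, then (1) gives $x_k=x_i$ and $y_k=y_i$. Hence $\|\phi_k(\xi)\|\leq ab\,2^{i-k}$. Apply this to each $\xi_n$. The terms with $i<k-g$ contribute at most $\rho/2$ to $\|\phi_k(\eta)\|$, and (2) follows.

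For (3), take the least $k$ with $\alpha_k\geq2|\eta|$. Then $1/(2a)<|\eta|/\alpha_k\leq1/2$, so $k$ is active.

For (4), let $j=\max T(\cG)$. Then $\cG$ is covered by two half-open intervals of length $2^j$. We apply induction to the two parts.
\end{proof}

Let $\psi_i(x)=(\#D_i)^{-1}\sum_{d\in D_i}e^{-2\pi\sqrt{-1}\,dx}$, so that
\[
\widehat{\mu_\bt}(\xi)=\prod_{i=1}^q\prod_{n\geq1}\psi_i(t_i\xi/b_i^n).
\]
Under \eqref{norm} we have $|\psi_i|<1$ away from the integers. Each active position $k$ with $\alpha_k,\beta_k>1$ gives a factor of modulus at most $1-c$, and each factor arises from boundedly many $k$. Therefore
\begin{equation}\label{decay}
|\widehat{\mu_\bt}(\xi)|\leq C2^{-c\#S(\xi)}.
\end{equation}

\subsection{Slices and Fourier averages}
The following is the hyperplane case of \cite[Theorem 1.15]{CS}. For two bases it is due to Shmerkin \cite{Sh}, see also Wu \cite{Wu}.

\begin{thm}\label{SLICE}
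Let the system be supercritical, and let $\delta>0$ and $\Lambda\geq1$. There is a constant $C_\delta$ with the following property. If a hyperplane $P$ has a normal vector whose coordinates have moduli in $[\Lambda^{-1},\Lambda]$, then for all $0<\varrho\leq1$ the set $K\cap P$ can be covered by $C_\delta\varrho^{-(s-1+\delta)}$ cubes of side $\varrho$.
\end{thm}

We use it through the partial products
\[
W_{k,k'}(\xi)=\prod_{i=1}^q\ \prod_{2^k<b_i^n\leq2^{k'}}|\psi_i(t_i\xi/b_i^n)|^2.
\]
The next lemma does not need the condition $\gcd D_i=1$.

\begin{lem}\label{BLOCK}
Let the system be supercritical, let $\delta>0$, and let $L$ be large in terms of $\delta$. Let $\bt\in[\Lambda^{-1},\Lambda]^q$ and $k\geq0$. If a real interval of length $2^{k+L}$ is cut into $2^L$ intervals $Q$ of length $2^k$, then
\[
\sum_Q\sup_QW_{k,k+L}\leq2^{\delta L}.
\]
\end{lem}

\begin{proof}
We first show that, for all $\delta>0$ and $\Lambda\geq1$,
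\begin{equation}\label{frost}
\mu_\bt([x-\varrho,x+\varrho])\leq C_\delta\varrho^{1-2\delta}.
\end{equation}
Put $\Lambda'=\Lambda\max b_i$. Consider the compact family of hyperplanes which meet $[-1,2]^q$ and have a normal in $[1/\Lambda',\Lambda']^q$. By Theorem \ref{SLICE}, each of them meets at most $C_\delta2^{n(s-1+\delta)}$ cylinders of generation $n$. For fixed $n$, compactness gives $\kappa>0$ such that the same bound holds for their $\kappa$-neighbourhoods.

Now rescale each cylinder of generation $in$ to $K$ and use induction on $i$. The $\varrho$-neighbourhood of a hyperplane normal to $\bt$ meets at most $(CC_\delta2^{n(s-1+\delta)})^i$ cylinders of generation $in$, as long as $2^{in}\varrho\leq c\kappa$. Choosing $n$ with $CC_\delta\leq2^{\delta n}$ gives \eqref{frost}.

We have $W_{k,k+L}(2^kz)=|\widehat\sigma(z)|^2$, where $\sigma$ is the law of the finite sum $\sum_it_i\sum_n\omega_{i,n}2^kb_i^{-n}$, taken over $2^k<b_i^n\leq2^{k+L}$. Adding all later digits moves this sum by $O(2^{-L})$ and gives a measure $\mu_{\bt'}$ with $t_i\leq t_i'\leq b_it_i$. So $\sigma$ satisfies \eqref{frost} for $\varrho=2^{-L}$. For any $z_0$ and any complex measure $\sigma'$ with $|\sigma'|\leq C\sigma$, a Gaussian majorant gives
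\[
\int_{|z-z_0|\leq2^L}|\widehat{\sigma'}(z)|^2dz\leq C2^L\iint e^{-\pi4^L(x-y)^2}d\sigma(x)d\sigma(y)\leq C_\delta2^{2\delta L}.
\]
This applies to $F=\widehat\sigma$ and to its derivative. On a unit interval we have $\sup|F|^2\leq2\int(|F|^2+|F'|^2)$. Summing over the intervals, and replacing $\delta$ by $\delta/3$, proves the lemma.
\end{proof}

\subsection{Two results from Diophantine approximation}
Let $\hgt$ denote the absolute logarithmic height. Multiplicative independence gives
\begin{equation}\label{height}
\hgt(a^ib^j)\geq c\max(|i|,|j|).
\end{equation}
We need Baker's theorem in the following form, which is a special case of \cite[Corollary 2.3]{Ma}.

\begin{thm}\label{BAKER}
Let $\gamma>0$ be algebraic with $\hgt(\gamma)\leq H$, where $H\geq1$, and let $i,j$ be integers with $|i|,|j|\leq E$. Then either $\gamma a^ib^j=1$, or
\[
|\gamma a^ib^j-1|\geq2^{-CH\log(2+E/H)},
\]
where $C$ depends only on $a$, $b$ and the degree of $\gamma$.
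\end{thm}

For an integer $z\neq0$, let $z^*$ be its largest positive divisor coprime to $ab$. The next result is a consequence of the Subspace Theorem due to Evertse \cite[Theorem 2]{Ev}, see also \cite[Proposition 2.1]{BE}. We state two cases of it over $\mathbb{Q}$. In the first the sum is measured at infinity, and in the second it is measured at infinity and at the primes dividing $ab$.

\begin{thm}\label{EV}
For $n\geq1$ and $\epsilon>0$ there is $c_{n,\epsilon}>0$ with the following property. Let $z=z_1+\dots+z_n$ be a sum of integers with no vanishing non-empty subsum, and let $Z=\max|z_i|$. Then
\[
|z|\prod_iz_i^*\geq c_{n,\epsilon}Z^{1-\epsilon}\qquad\text{and}\qquad z^*\prod_iz_i^*\geq\frac{c_{n,\epsilon}Z^{1-\epsilon}}{\gcd(z_1,\dots,z_n)}.
\]
\end{thm}

\subsection{Sparse frequencies repel each other}
An integer with few active positions gives a good approximation to $t$. Comparing two such integers eliminates $t$, and this is why the next three lemmas hold uniformly in $t$.

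The \emph{depth} of a position $k$ in $\eta$ is $\tau(\eta)-k$. For integers $1\leq d<d'\leq\tau(\eta)$, we say that $\eta$ is \emph{silent on $[d,d')$} if no active position has depth in $[d,d')$. Suppose that this holds and that $d'\geq C$, and put $k=\tau(\eta)-d$. By Lemma \ref{BASIC}(1), we have $x_k=\eta(1+O(2^{-d'}))$ and $y_k=t\eta(1+O(2^{-d'}))$. The integers $x_k/\alpha_k$ and $y_k/\beta_k$ are $O(2^d)$. Hence
\begin{equation}\label{approx}
t\alpha_k/\beta_k=\gamma\,(1+O(2^{-d'}))\quad\text{for a rational }\gamma>0\text{ with }\hgt(\gamma)\leq Cd.
\end{equation}

The first lemma is a two-point version of Stewart's argument \cite{St}. Until Section \ref{finish} we only use it with $n=n'=0$.

\begin{lem}\label{GAP}
There is a constant $C_1$ with the following property. Let $\eta,\eta'$ have tops $j,j'$. Suppose that they are both silent on $[d,d')$, with respect to the parameters $t\beta_n/\alpha_n$ and $t\beta_{n'}/\alpha_{n'}$ respectively. Put $E=|(j-n)-(j'-n')|$. If $d'\geq C_1d\log(2+E/d)$, then $E\leq C_1d$.
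\end{lem}

\begin{proof}
Divide the two relations \eqref{approx}. We obtain $\gamma a^ib^{i'}=1+O(2^{-d'})$, where $\gamma$ is a rational of height $O(d)$, and where $|i|\log a$ and $|i'|\log b$ are both $E+O(1)$. If $C_1$ is large, Theorem \ref{BAKER} forces $\gamma a^ib^{i'}=1$. Now \eqref{height} gives $E=O(d)$.
\end{proof}

\begin{lem}\label{PATTERN}
There are constants $c_2\in(0,1)$ and $C_2$ with the following property. Let $L\geq C_2$ and $1\leq\omega\leq L$. An interval of length at most $2^{c_2L}$ contains at most $(C_2L/\omega)^\omega$ positions $j\geq L$ which are tops of integers $\eta$ with $\#(S(\eta)\cap(j-L,j])\leq\omega$.
\end{lem}

\begin{proof}
Record the bounded integers $x_j/\alpha_j$ and $y_j/\beta_j$. For each active $k\in(j-L,j]$, record its depth and the numbers $(x_{k-1}-x_k)/\alpha_j$ and $(y_{k-1}-y_k)/\beta_j$. Given the depth, these two numbers have boundedly many possible values. Indeed, each is a bounded integer times a power of $a$ or $b$ comparable to $2^{k-j}$. So there are at most $(CL/\omega)^\omega$ records.

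A record determines $x_{j-L}/\alpha_j$ and $y_{j-L}/\beta_j$. Hence it determines $t\alpha_j/\beta_j$ up to a factor $1+O(2^{-L})$. If $j$ and $j'$ in our interval have the same record, then $\alpha_j\beta_{j'}/(\alpha_{j'}\beta_j)=1+O(2^{-L})$. For small $c_2$, Theorem \ref{BAKER} shows that this ratio equals $1$. Then $\alpha_j=\alpha_{j'}$, and so $|j-j'|\leq C$.
\end{proof}

The third lemma allows blocks of arbitrary digits. Let $m$ be a large power of $2$. For $u$ a power of $2$ and $\ell\geq2u$, put
\[
m_u=\max(m,u^{1/4}),\qquad h(\ell,u)=m^{-5}2^{\ell-\lceil3u/2\rceil}.
\]
We say that $\eta$ is \emph{$(\ell,u)$-sparse} if $\tau(\eta)\geq2^\ell$ and its active positions of depth in $[0,2^{\ell-2}]$ can be covered by at most $m_u^2$ intervals of length $h(\ell,u)$.

\begin{lem}\label{REPEL}
Let $m$ be large, let $\ell$ be large in terms of $m$, and let $u\leq\ell/2$ be a power of $2$. If $\eta,\eta'$ are $(\ell,u)$-sparse and their tops satisfy $|j-j'|\leq2^\ell$, then $|j-j'|<2^{\ell-u}$.
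\end{lem}

\begin{proof}
Write $h=h(\ell,u)$, and suppose first that $u\geq m^4$. Put $d_i=2^{\ell-3u/2}u^{2i}$, and consider the ranges of depths $[d_i,d_{i+1})$ for $0\leq i\leq4\sqrt u$. They all end before $2^{\ell-5u/4}$. Each of the at most $2\sqrt u$ covering intervals meets at most two ranges. So both integers are silent on one of them. Since $u^2\geq C_1\log(2+2^{3u/2})$, Lemma \ref{GAP} gives $|j-j'|\leq C_12^{\ell-5u/4}<2^{\ell-u}$.

Now let $u<m^4$, and suppose that $|j-j'|\geq2^{\ell-u}$. Put $P=2^{\ell-u-2}$, so that $h\leq4P/m^5$. Let $x=x_{j-P}(\eta)$ and $y=y_{j-P}(\eta)$, and define $x',y'$ from $\eta'$ and $j'$ in the same way. Both $y/x$ and $y'/x'$ equal $t(1+O(2^{-P}))$. Hence
\begin{equation}\label{det}
|xy'-x'y|\leq C2^{-P}|xy'|.
\end{equation}
Write $x=x_j+\sum_{j-P<k\leq j}(x_{k-1}-x_k)$, and group the non-zero terms according to the covering intervals, which we may take to be disjoint. This expresses $x$ as a sum of at most $m^2+1$ terms $e\alpha_k$, with $j-P\leq k\leq j$ and $e$ an integer with $|e|\leq C2^h\leq2^{2h}$. We expand $y,x',y'$ in the same way and multiply out, discarding zero terms. With $j_0=\min(j,j')-P$, we obtain
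\[
\frac{xy'-x'y}{\alpha_{j_0}\beta_{j_0}}=z_1+\dots+z_n,\qquad n\leq8m^4.
\]
The $z_i$ are non-zero integers with $\log|z_i|\leq2^{\ell+1}$ and $z_i^*\leq2^{4h}$. In particular, $\prod z_i^*\leq2^{128P/m}$.

We apply Theorem \ref{EV} with $\epsilon=2^{-m^4-3}/m$, so that $|z_i|^\epsilon\leq2^{P/m}$. As $\ell$ is large in terms of $m$, the constants in that theorem are at least $2^{-P/m}$.

Consider a minimal vanishing subsum of the $z_i$. We apply the second inequality of Theorem \ref{EV} to all but one of its terms. It shows that the ratio of any two terms of the subsum has height $O(P/m)$. On the other hand, the ratio of a term from $xy'$ to a term from $x'y$ is a rational of height $O(h)$, times a power of $b$, times a ratio $\alpha_k/\alpha_{k'}$ with $|k-k'|\geq3P$. By \eqref{height}, it has height at least $cP$. Since $m$ is large, no minimal vanishing subsum contains terms from both products.

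We now delete minimal vanishing subsums until none is left. The remaining terms from $xy'$ still have the same sum, so one of them has modulus at least $1/n$ times the modulus of that sum. The first inequality of Theorem \ref{EV} gives
\[
|xy'-x'y|\geq n^{-1}2^{-130P/m}|xy'|.
\]
This contradicts \eqref{det}.
\end{proof}

\section{Proof of Theorem \ref{FOUR}}

Fix $t$ and $X$, write $R=R(t,X)$, and put
\[
\cF_w=\{\xi\in\Z:|\xi|\leq X,\ \#S(\xi)\leq w\}.
\]
The argument has three steps. First, we split $\cF_w$ into few classes $\cG$ for which $T(\cG)$ has $O(w)$ elements. Next, we use sumsets to place all the active positions in a common set of size $O(w)$. Finally, we estimate the Fourier mass of the frequencies whose active positions lie in a given set. We write $\Ent$ for Shannon entropy and $\Ent_2$ for the binary entropy function.

\subsection{Locating the tops of differences}
A \emph{node of level $\ell$} is an interval of positions $I=[k,k+2^\ell)$ with $k\geq2^\ell$. We put $I^+=[k-2^{\ell-1},k+2^\ell)$. If $I'\subset I$ are nodes, then $I'^+\subset I^+$. The intervals $I_r$ are nodes, and each position lies in at most two of the $I_r^+$.

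\begin{prop}\label{TREE}
For $\epsilon>0$ and $p\geq1$ there is $L(\epsilon,p)$ with the following property. Let $w\geq1$, and let $\cI$ be a family of at most $w$ disjoint nodes. Let $\cF$ be a finite set of integers, each with at most $w$ active positions in $\bigcup_{I\in\cI}I^+$. Then $\cF$ can be partitioned into at most $2^{\epsilon w}$ classes. For each class $\cG$ there is a family $\cU$ of at most $2w$ disjoint nodes, each of length at most $L(\epsilon,p)$, such that
\[
T(p\cG)\cap\bigcup\cI\subset\bigcup\cU.
\]
\end{prop}

\begin{proof}
Choose a power of two $m\geq4p$ which is large in terms of $\epsilon$. Choose $\ell_0$ so that, for all $\ell>\ell_0$ and $u\leq\ell/2$, Lemma \ref{REPEL} applies and $g(p)\leq h(\ell,u)$. We take $L(\epsilon,p)=2^{\ell_0}$.

Let $I$ be a node of level $\ell>\ell_0$. A \emph{step} for $I$ is a power of two $u$ with $u\mid\ell$ and $u\leq\ell/2$. By Lemma \ref{REPEL}, the tops in $I$ of all $(\ell,u)$-sparse integers lie in a single node $I(u)\subset I$ of level $\ell-u$. We fix such a node for each $I$ and $u$.

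We say that $\xi$ is \emph{light} at $(I,u)$ if $S(\xi)\cap I^+$ can be covered by at most $m_u$ intervals of length $h(\ell,u)$, and \emph{heavy} otherwise. Consider a signed sum of $2p$ light integers whose top is in $I$. It is $(\ell,u)$-sparse by Lemma \ref{BASIC}(2), since $4pm_u\leq m_u^2$. So its top lies in $I(u)$.

For each $\xi\in\cF$ we run the following procedure, starting from the family $\cI$. Take the leftmost node $I$ of level greater than $\ell_0$, and test its steps $u$ in decreasing order. At the first $u$ for which $\xi$ is light, replace $I$ by $I(u)$. If all the tests are heavy, replace $I$ by its two halves. Stop when all levels are at most $\ell_0$.

We put two integers in the same class if they give the same sequence of answers. They then give the same final family $\cU$. No replacement discards a point of $T(p\cG)$, so the required inclusion holds. It remains to count nodes and classes.

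Let $N_u$ be the number of tests with step $u$ in one run, and let $H_u$ be the number of heavy ones. Call a dyadic interval \emph{branching} if both of its halves meet $S(\xi)\cap\bigcup_{I\in\cI}I^+$. There are at most $w$ branching intervals. Suppose that the test at $(I,u)$ is heavy. The at most three dyadic intervals of length $2^\ell$ which meet $I^+$ then contain at least $m_u-3$ branching intervals with lengths in $(h(\ell,u),2^\ell]$. For fixed $u$, a branching interval is counted for $O(\log m)$ multiples $\ell$ of $u$. For each $\ell$ it is counted for at most three nodes, because the nodes of one level are disjoint. Therefore
\[
H_u\leq\theta_uw,\qquad\text{where }\theta_u=C(\log m)/m_u\leq1/2.
\]
There are at most $H_1\leq w$ halvings, so $\#\cU\leq2w$. For the same reason, the nodes which occur in the run can be partitioned into at most $2w$ paths, in which each node is followed by one that replaces it.

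We claim that $N_u\leq2H_{2u}+4w\leq6w$. A test with step $u$ at level $\ell$ is of one of three kinds.

If $2u$ is also a step, then the test directly follows a heavy test with step $2u$. There are at most $H_{2u}$ such tests. If $\ell=2u$, there is at most one such test on each path.

Otherwise $\ell\geq3u$ is an odd multiple of $u$. Unless this is the first test of the third kind on its path, the path contains a node of level at least $\ell+2u$. A move which jumps strictly over a multiple of $2u$ has step larger than $2u$, and so it ends at a multiple of $2u$. As the path visits level $\ell$, it must therefore visit level $\ell+u$. There the step $2u$ was tested and found heavy. So there are at most $H_{2u}+2w$ tests of the third kind, and the claim follows.

The sequence of answers is determined if we know, for each $u$, which of the successive tests with step $u$ are heavy. Hence the number of classes is at most $\prod_u2^{6w\Ent_2(\theta_u)}$. Since $\Ent_2(\theta)\leq2\sqrt\theta$ and $u$ runs over powers of $2$,
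\[
\sum_u\Ent_2(\theta_u)\leq C(\log m)^{3/2}m^{-1/2}\leq\epsilon/6.\qedhere
\]
\end{proof}

Taking $\epsilon=p=1$ and using Lemma \ref{BASIC}(4), we obtain the following.

\begin{cor}\label{EXP}
In Proposition \ref{TREE}, suppose in addition that $T(\cF)\subset\{0\}\cup\bigcup\cI$. Then $\#\cF\leq2^{Cw}$.
\end{cor}

\subsection{A common set of positions}
The members of one class may still have active positions in very different places. If this happened too often, then sums of many members would have large entropy, and Corollary \ref{EXP} rules that out. The use of entropy increments of repeated sums is familiar from the work of Kaimanovich and Vershik \cite{KV}.

\begin{prop}\label{CONT}
For $\epsilon\in(0,1)$ there is $A=A(\epsilon)$ with the following property. Let $w\geq A+R$, and let $\PP$ be a probability measure on $\cF_w$. Then there is a set $S$ of at most $Aw$ positions such that
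\[
\PP(S(\xi)\subset S)\geq2^{-C\epsilon w}.
\]
The constant $C$ does not depend on $\epsilon$.
\end{prop}

\begin{proof}
Put $J=\lceil1/\epsilon\rceil$. We choose integers $J\leq p_1\leq\dots\leq p_J$ in turn. With $g_i=g(p_i)$ and $L_i=L(\epsilon/J,p_i)$, we require that
\begin{equation}\label{pchoice}
(g_i+1)\sum_{i'<i}(2L_{i'}+g_{i'})\leq\epsilon p_i.
\end{equation}
This is possible because $g(p)$ grows logarithmically. We then choose $r_0$ large in terms of $\epsilon$ and $p_J$, and finally we choose $A\geq r_0$ large.

\emph{Step 1: the relevant dyadic ranges.} We say that $r\geq r_0$ is \emph{marked} for $\xi$ if $\#(S(\xi)\cap I_r^+)\geq(\log r)^{3/2}$. The sum of $(\log r)^{3/2}$ over the marked $r$ is at most $2w$. So at most $w$ values are marked, and the number of possible sets of marked values is at most
\[
2^{2\epsilon w}\prod_{r\geq r_0}\bigl(1+2^{-\epsilon(\log r)^{3/2}}\bigr)\leq2^{2\epsilon w+1}.
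\]
We keep only the integers with the most likely marked set. Let $\cI$ consist of the $I_r$ for which $r<r_0$, or $r$ is marked, or $r$ is counted by $R$. Then $\#\cI\leq2w$.

Let $\eta$ be a signed sum of at most $2p_J$ of the remaining integers, with top in $I_r$, where $r\geq r_0$. Then $2^r\leq\log(2p_JX)$, and hence $2^r\leq2\log X$. Suppose that $r$ is not exceptional. By Lemma \ref{BASIC}(2), one of the summands has at least $(\log r)^2/(2p_J(g_J+1))$ active positions in $I_r^+$, and so $r$ is marked. Thus every non-zero signed sum of at most $2p_J$ remaining integers has its top in $\{0\}\cup\bigcup\cI$.

\emph{Step 2: a small sumset.} For each $i\leq J$, apply Proposition \ref{TREE} with $\epsilon/J$, $p_i$ and $2w$. We keep the most likely class of the common refinement of these $J$ partitions. It comes with families $\cU_1,\dots,\cU_J$ of at most $4w$ nodes each. Put
\[
V_i=\bigcup_{I\in\cU_i}(I^++[-g_i,0]),\qquad V_{<i}=\bigcup_{i'<i}V_{i'}.
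\]
Then $\#V_i\leq4w(2L_i+g_i)$. The sets $V_i\setminus V_{<i}$ are disjoint, so each $\xi$ has at most $\epsilon w$ active positions in one of them. We choose the index $i$ for which this is most likely, and keep the integers for which it holds. The resulting set $\cG$ satisfies
\[
\PP(\cG)\geq2^{-4\epsilon w-1}/J\geq2^{-5\epsilon w}.
\]

Write $p=p_i$ and $g=g_i$. Let $\zeta\in p\cG$, and consider its active positions $k$ in $\bigcup_{I\in\cU_i}I^+$. By \eqref{pchoice}, at most $4\epsilon pw$ of them lie in $V_{<i}+[0,g]$. The others satisfy $[k-g,k]\subset V_i\setminus V_{<i}$. Summing \eqref{sum} over these $k$ shows that there are at most $C\epsilon pw$ of them. We also have $\#\cU_i\leq4\epsilon pw$ and $T(p\cG)\subset\{0\}\cup\bigcup\cU_i$. Corollary \ref{EXP}, applied to $p\cG$ and $\cU_i$, gives
\begin{equation}\label{small}
\#(p\cG)\leq2^{C\epsilon pw}.
\end{equation}

\emph{Step 3: the set $S$.} Let $\xi,\xi_1,\dots,\xi_p$ be independent with law $\PP(\cdot\mid\cG)$. Put $\zeta_n=\xi_1+\dots+\xi_n$, with $\zeta_0=0$. By \eqref{small}, there is $n<p$ with $\Ent(\zeta_{n+1})-\Ent(\zeta_n)\leq C\epsilon w$. This difference is the mutual information of $\xi$ and $Y=\xi+\zeta_n$.

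The random set $\Gamma=\bigcup_{l\leq p}S(\xi_l)+[0,g]$ is independent of $\xi$. Let $\pi_k$ be the probability that $k\in\Gamma$, so that $\sum_k\pi_k\leq p(g+1)w$. For a small $\theta>0$, put
\[
S_0=\{k:\pi_k>\theta\},\qquad\Omega=(S(\xi)\cap\Gamma)\setminus S_0.
\]
A position $k$ lies in $\Omega$ with probability at most $\pi_k^2$. If $\theta$ is small in terms of $\epsilon$ and $p_J$, then
\[
\Ent(\Omega)\leq\sum_{k\notin S_0}\Ent_2(\pi_k^2)\leq C\theta^{1/2}\sum_k\pi_k\leq\epsilon w.
\]
So the mutual information of $\xi$ and the pair $(Y,\Omega)$ is at most $C\epsilon w$.

Since $\xi=Y-\xi_1-\dots-\xi_n$, Lemma \ref{BASIC}(2) gives
\[
S(\xi)\subset S_{Y,\Omega}:=S_0\cup\Omega\cup(S(Y)+[0,g]).
\]
It also gives $\#S(Y)\leq p(g+1)w$, and so $\#S_{Y,\Omega}\leq Aw$. The mutual information is the average, over $(Y,\Omega)$, of the relative entropy of the conditional law of $\xi$ with respect to $\PP(\cdot\mid\cG)$. Fix a value of $(Y,\Omega)$ for which this relative entropy is at most $C\epsilon w$, and let $S=S_{Y,\Omega}$. The conditional law is supported on the event $\{S(\xi)\subset S\}$. Hence
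\[
-\log\PP(S(\xi)\subset S\mid\cG)\leq C\epsilon w.
\]
Together with the lower bound for $\PP(\cG)$, this proves the proposition.
\end{proof}

\subsection{Frequencies with prescribed positions}\label{presc}
Fix an integer $M$ with $s(1-1/M)>1$. For $1\leq e\leq M$, let $\mu^{(e)}$ be obtained from $\mu_\bt$ by setting to zero, in every base, the digits whose index is congruent to $e$ modulo $M$. This is the measure $\mu_\bt$ of a supercritical system with bases $b_i^M$. In this subsection $e$ is fixed, and the products $W_{k,k'}$ refer to that system. Active positions are still defined using $a$, $b$ and $t$.

\begin{prop}\label{FIXED}
For every $\delta\in(0,1)$ and every finite set $S$ of positions,
\[
\sum_{|\xi|\leq X,\ S(\xi)\subset S}|\widehat{\mu^{(e)}}(\xi)|^2\leq2^{C\delta\#S+C_\delta(1+R)}.
\]
\end{prop}

\begin{proof}
Let $\cF$ be the set of integers in the sum. By Lemma \ref{BASIC}(2),(3), we may enlarge $S$ by a bounded factor so that it contains $S(\eta)$ and $\tau(\eta)$ for every non-zero $\eta\in\cF-\cF$. Put $S_r=S\cap I_r^+$.

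Fix a constant $\sigma\in(0,1)$ with $(C_2/\sigma)^\sigma\leq2^{c_2/20}$, and let $L$ be large in terms of $\delta$. We call a position $j$ \emph{dense} if $\#(S\cap(j-L,j])>\sigma L$. Dense positions will be handled by Lemma \ref{BLOCK}. The others are handled by the following claim.

\smallskip
\emph{Claim. For each $r\geq0$ there is $F_r\subset S_r$ with $\#F_r\leq\delta\#S_r$ and the following property. Let $T_r$ be the set of non-dense $j\in S\cap I_r$ which are tops of integers $\eta$ with $S(\eta)\subset S\setminus F_r$. Then $\#T_r\leq\delta\#S_r+C_\delta$.}
\smallskip

To prove it, put
\[
L'=\lfloor2^{c_2L}\rfloor,\qquad\lambda_0=\lfloor c_2L'\rfloor,\qquad\lambda_{i+1}=\lambda_i^5,\qquad K_i=2^{\lambda_i^{1/4}}.
\]
If $r\leq\lambda_0+2$, we take $F_r=\emptyset$. So assume that $r>\lambda_0+2$. Write $N(j,d)=\#(S_r\cap[j-d,j+d])$. We say that $j\in S_r$ is \emph{$i$-thin} if $N(j,2^{\lambda_i})\leq K_i$.

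We construct $F_r$ so as to create long gaps around most thin points. Fix $i$ with $\lambda=\lambda_i\leq r$. Consider the radii $d_n=2^{n\lceil\sqrt\lambda\rceil}$ for $0\leq n\leq n_1$, where $n_1$ is maximal with $d_{n_1}\leq2^{\lambda-2}$. Then $n_1\geq\sqrt\lambda/2$. An $i$-thin point $j$ satisfies
\begin{equation}\label{unstable}
N(j,d_{n+1})>(1+\lambda^{-1/8})N(j,d_n)
\end{equation}
for at most $\lambda^{3/8}$ values of $n<n_1$. So we can fix $n$ for which \eqref{unstable} holds for at most $2\lambda^{-1/8}\#S_r$ of the $i$-thin points. We call these points \emph{$i$-unstable}, and the other $i$-thin points \emph{$i$-stable}. We put into $F_r$ every $k\in S_r$ with
\[
4d_n\leq|k-j|<d_{n+1}/2\quad\text{for some $i$-stable }j.
\]

To count these $k$, choose a maximal set of $i$-stable points $j_0$ with mutual distances greater than $2d_n$. Each such $k$ satisfies $d_n<|k-j_0|\leq d_{n+1}$ for some $j_0$. So there are at most
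\[
\lambda^{-1/8}\sum_{j_0}N(j_0,d_n)\leq\lambda^{-1/8}\#S_r
\]
of them. Summing over $i$ gives $\#F_r\leq\delta\#S_r$. In the same way, at most $\delta\#S_r/4$ points are unstable for some $i$. Let $T_r'$ be $T_r$ with these points removed.

Suppose that $j,j'\in T_r'$ are both $i$-thin. If $\lambda_i\leq r$, the corresponding integers are silent on $[4d_n,d_{n+1}/2)$. The ratio of these endpoints is at least $2^{\sqrt{\lambda_i}-3}$, which exceeds $C_1\log(2+2^{\lambda_{i+1}})$. So Lemma \ref{GAP} gives
\begin{equation}\label{descent}
|j-j'|\leq2^{\lambda_{i+1}}\quad\Longrightarrow\quad|j-j'|\leq2^{\lambda_i}.
\end{equation}
If $\lambda_i>r$, this implication is trivial.

We now count $T_r'$, using the following observation. Suppose that a set of positions has at most $K'$ points in any interval of length $d$, and that $N(j,d)\geq K''$ at each of its points. Then it has at most $3K'\#S_r/K''$ points. This follows by cutting the line into intervals of length $d$. Each $j\in T_r'$ is of one of four types.
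\begin{itemize}
\item $N(j,L')>L'^{1/10}$. As $j$ is not dense, Lemma \ref{PATTERN} with $\omega=\sigma L$ allows at most $2L'^{1/20}$ such points in an interval of length $L'$. In total there are at most $6L'^{-1/20}\#S_r$.
\item $N(j,L')\leq L'^{1/10}$, and $j$ is not $0$-thin. Lemma \ref{PATTERN}, with $L'$ in place of $L$ and $\omega=L'^{1/10}$, allows at most $2^{L'^{1/8}}$ such points in an interval of length $2^{\lambda_0}$. In total there are at most $3\cdot2^{L'^{1/8}}\#S_r/K_0$.
\item For some $i\geq0$, the point $j$ is $i'$-thin for all $i'\leq i$ but is not $(i+1)$-thin. By repeated use of \eqref{descent}, there are at most $2^{\lambda_0}+1$ such points in an interval of length $2^{\lambda_{i+1}}$. In total there are at most $3(2^{\lambda_0}+1)\#S_r\sum_{i\geq0}2^{-\lambda_i^{5/4}}$.
\item The point $j$ is $i$-thin for all $i$. By \eqref{descent}, there are at most $2^{\lambda_0}+1$ such points.
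\end{itemize}
For large $L$, each of the first three totals is at most $\delta\#S_r/4$. This proves the claim.

Consider those $r$ for which $I_r$ meets $T(\cF)$. They satisfy $2^r\leq2\log X$. If such an $r\geq2$ is not exceptional, then $\#S_r>(\log r)^2$. So the constant $C_\delta$ in the claim is at most $\delta\#S_r$ for all but $R+O_\delta(1)$ of these $r$. Let $T=\{0\}\cup\bigcup T_r$ and $F=\bigcup F_r$, with the unions taken over these $r$. Then
\[
\#T\leq4\delta\#S+C_\delta(1+R),\qquad\#F\leq2\delta\#S.
\]
Cut $\R^2/\Z^2$ into squares of side $\rho$, and classify $\xi\in\cF$ according to the squares which contain $\phi_k(\xi)$ for $k\in F$. There are at most $C^{\#F}$ classes. A difference of two members of one class $\cG$ has no active position in $F$. Hence every element of $T(\cG)$ is dense or lies in $T$.

Fix a class $\cG$ and put
\[
\Psi(k)=\sup_Q\sum_{\xi\in\cG\cap Q}W_{0,k}(\xi),
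\]
where $Q$ runs over the half-open intervals of length $2^k$. We have $\Psi(0)\leq1$ and $\Psi(k+1)\leq2\Psi(k)$. If $k\notin T(\cG)$, then the part of $\cG$ in a half-open interval of length $2^{k+1}$ has diameter less than $2^k$, and so $\Psi(k+1)\leq\Psi(k)$. Finally, Lemma \ref{BLOCK} gives $\Psi(k+L)\leq2^{\delta L}\Psi(k)$.

At most $2\#S/(\sigma L)$ of the blocks $[nL,(n+1)L)$ contain a dense position. We cross these blocks using the last inequality, and we cross the others one position at a time. For all large $k$ we obtain
\[
\sum_{\xi\in\cG}|\widehat{\mu^{(e)}}(\xi)|^2\leq\Psi(k)\leq2^{\#T+2\delta\#S/\sigma}.
\]
Summing over the classes completes the proof.
\end{proof}

\section{Finishing the proofs of Theorem \ref{FOUR} and Proposition \ref{EXC}}\label{finish}

\begin{proof}[Proof of Theorem \ref{FOUR}]
Let $\epsilon\in(0,1)$ and $w\geq A(\epsilon)+R$. Apply Proposition \ref{CONT} to the probability measure on $\cF_w$ proportional to $|\widehat{\mu^{(e)}}|^2$. Then apply Proposition \ref{FIXED} to the resulting set $S$, with $\delta=\epsilon/A(\epsilon)$. We obtain
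\begin{equation}\label{key}
\sum_{\xi\in\cF_w}|\widehat{\mu^{(e)}}(\xi)|^2\leq2^{C\epsilon w+C_\epsilon(1+R)},
\end{equation}
where $C$ does not depend on $\epsilon$. The left side increases with $w$. So, after enlarging $C_\epsilon$, the bound holds for all $w\geq1$.

Split the product formula for $\widehat{\mu_\bt}(\xi)$ into $M$ parts, according to the residue of the digit index modulo $M$. One of the parts has modulus at most $|\widehat{\mu_\bt}(\xi)|^{1/M}$, and the product of the others is some $\widehat{\mu^{(e)}}(\xi)$. By \eqref{decay},
\[
|\widehat{\mu_\bt}(\xi)|^2\leq C2^{-2c\#S(\xi)/M}\sum_{e=1}^M|\widehat{\mu^{(e)}}(\xi)|^2.
\]
Choose $\epsilon$ so that $C\epsilon\leq c/M$ in \eqref{key}. Summing over the values of $w=\#S(\xi)$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{EXC}]
Here constants may depend on $t$. We may assume that $r$ is large, since the remaining values of $r$ contribute a bounded amount to each count.

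Suppose that two integers have tops at least $2^r$, and that each has at most $\sqrt r$ active positions of depth in $[0,2^{r-2}]$. Put $d_i=2^{i\lceil r^{1/3}\rceil}$. Then both integers are silent on one of the ranges $[d_i,d_{i+1})$ with $0\leq i\leq2\sqrt r$. These ranges all end before $2^{r/2}$. In the notation of Lemma \ref{GAP}, it follows that
\begin{equation}\label{dich}
E\leq C_12^{r/2}\qquad\text{or}\qquad\log E\geq2^{r^{1/4}}.
\end{equation}

For (1), suppose that $r$ and $r'$ are exceptional for the same parameter, and that $r+2\leq r'\leq2^{r^{1/4}}-1$. Then $(\log r')^2\leq\sqrt r$, and the distance between the two tops satisfies $2^r\leq E<2^{r'+1}$. This contradicts \eqref{dich}. So the number of exceptional values up to $r_1$ is $O(1+\log^*r_1)$, uniformly in $n$.

For (2), suppose that $r$ is exceptional for both $t\beta_n/\alpha_n$ and $t\beta_{n'}/\alpha_{n'}$. Then $E$ differs from $|n-n'|$ by at most $2^r$. By \eqref{dich}, either $|n-n'|\leq2^{r+1}$ or $|n-n'|\geq4^r$. So $r$ is exceptional for at most $C2^r(1+M4^{-r})$ values of $n\leq M$. Summing over $r$ with $2^r\leq2M$ gives (2).

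For (3), suppose that $r$ is exceptional for $t\alpha_n/\beta_n$ and that $2^r\geq n$. The corresponding integer is silent on some range $[d,d')$ with $d\leq2^{r/2}$ and $d'\geq2^{r^{1/3}}d$. By \eqref{approx},
\[
\frac t\gamma\cdot\frac{\alpha_n\alpha_k}{\beta_n\beta_k}=1+O(2^{-d'}),
\]
where $2^{r-1}\leq k\leq2^{r+1}$ and $t/\gamma$ is algebraic, of fixed degree and of height $O(d)$. By \eqref{height}, the second factor on the left has height at least $c2^r$. So the left side is not $1$. Theorem \ref{BAKER} now gives $d'\leq Cdr$, which is false for large $r$. Thus every large exceptional $r$ satisfies $2^r<n$, and (3) follows.
\end{proof}

\section{Further remarks and related problems}

\subsection{The iterated logarithm is necessary}\label{sharp}
The rescaling argument which shows that $B_3+B_4$ has lower density zero, see \cite{Bl}, also shows that Theorem \ref{MAIN}(2) is optimal. We include it in order to keep track of the rate.

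Let $F(x)=\#((B_3+B_4)\cap[0,x))$, where $x$ is a large integer. Dirichlet's theorem gives positive integers $k,l=O(x)$ with $|4^l/3^k-1|\leq1/(100x)$, and $k$ is necessarily large. An element of $B_3+B_4$ below $3^kx$ has the form $3^ky+4^lz+v$, with $y\in B_3$, $z\in B_4$ and $0\leq v\leq3^k/2+4^l/3$. It therefore equals $3^k(y+z+\theta)$, where $y+z\leq x$ and $-0.02\leq\theta\leq0.86$. Hence
\[
F(3^kx)\leq(F(x)+1)(0.88\cdot3^k+1)\leq0.9\cdot3^kF(x).
\]
Iterating gives integers $x_i$ with $x_{i+1}\leq2^{Cx_i}$ and $F(x_i)\leq0.9^ix_i$. Since $\log^*x_i=O(i)$, there is $C'>1$ such that $F(N)\leq N/C'^{\,\log^*N}$ for infinitely many $N$.

\subsection{Pointwise statements}
Our estimates are in $L^2$, and our constants are ineffective because they depend on Theorem \ref{EV}. We obtain pointwise information about the density only when $s>2$. Yu's conjecture \cite{Yu} on the equation $x+y=z$ is a pointwise statement in the range $1<s<2$, and it remains open. The corresponding problem for measures is the following.

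\begin{ques}
In Theorem \ref{AC}, is the density of $\mu_\bt$ continuous for every $s>1$?
\end{ques}

\end{document}
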